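\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hh}{{\rm H}}
\newcommand{\Ct}{{\rm C}_2}
\newcommand{\MGL}{{\rm MGL}}
\newcommand{\MR}{{\rm MR}}
\newcommand{\MU}{{\rm MU}}
\newcommand{\MO}{{\rm MO}}
\newcommand{\MZ}{{\rm M}\mathbb{Z}}
\newcommand{\ReR}{{\rm Re}_{\mathbb{R}}}
\newcommand{\ReC}{{\rm Re}_{{\rm C}_2}}
\newcommand{\cW}{\mathcal{W}}
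\newcommand{\Sq}{{\rm Sq}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\cob}{{\rm cob}}
\newcommand{\cl}{{\rm cl}}

\begin{document}

\title[Real cobordism and algebraic models]{Real cobordism and\\ algebraic cycles on algebraic models of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we determine which mod 2 cohomology classes of a closed smooth manifold are algebraic on some real algebraic model. They are exactly the classes which lift to Real cobordism, and there is a single model on which all of them are algebraic. The proof describes the real realization of the classifying space of algebraic cobordism cycles in two ways: as homotopy fixed points of complex conjugation, and through the real points of smooth approximations. As applications, we show that every closed manifold without 2-torsion in its homology has a model with totally algebraic homology, and we disprove a conjecture of Benedetti and Ded\`o in dimension 12.
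\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the Nash--Tognoli theorem, every closed smooth manifold $M$ has an \emph{algebraic model}, i.e., it is diffeomorphic to the real locus $X(\R)$ of a smooth affine real variety. The classes of subvarieties form a subring $\Hh^*_\alg(X(\R))$ of $\Hh^*(M)=\Hh^*(M,\F_2)$, which depends heavily on the model. We call a class on $M$ \emph{potentially algebraic} if it is algebraic on some model. It is a long-standing problem in real algebraic geometry to describe these classes in terms of the topology of $M$.

It was originally hoped that all classes are potentially algebraic. Benedetti and Tognoli \cite{BT} proved this for the subring $A(M)$ generated by the Stiefel--Whitney classes of real vector bundles and the classes of smooth submanifolds. In general it is false, as shown by Benedetti and Ded\`o \cite{BD} in dimensions $\geq 11$ and by Teichner \cite{teichner} in dimensions $\geq 6$. A conjecture going back to \cite{BD} predicts that $A(M)$ contains all potentially algebraic classes; see Kucharz \cite{kucharz08,kucharz09} for a discussion of the problem and for partial results. Codimension two is governed by second Stiefel--Whitney classes, cf.~\cite{BD,BK}. In higher codimension there are necessary conditions, such as the integrality of squares \cite{AK93} and the constraints from equivariant cohomology in \cite{BW}, but to our knowledge no characterization. The goal of the present paper is to give one, in all dimensions and codimensions.

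\subsection{Algebraic classes and Real cobordism}

Let $\MR$ be the Real cobordism spectrum, i.e., $\MU$ with the action of $\Ct$ by complex conjugation. We use the motivic grading, so that $\Sigma^{2k,k}$ is suspension by the representation $\C^k$. For a space $M$ with trivial action, passing to geometric fixed points and applying the Thom class gives maps
\begin{equation}\label{eq:thom}
\MR^{2k,k}(M)\to\MO^k(M)\to\Hh^k(M).
\end{equation}

\begin{definition}
We denote the image of \eqref{eq:thom} by $\Hh^k_\cob(M)$.
\end{definition}

Concretely, for $M$ a finite complex, a class $x$ lies in $\Hh^k_\cob(M)$ if and only if for some $n$ there is a conjugation-equivariant map $M_+\wedge S^{\C^n}\to\MU(n+k)$ whose restriction to fixed points pulls the Thom class of $\MO(n+k)$ back to the $n$-fold suspension of $x$. Our main result is the following, cf.~Corollary~\ref{cor:necessary} and Theorem~\ref{thm:model}.

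\begin{theorem}\label{thm:main}
Let $M$ be a closed connected smooth manifold.
\begin{enumerate}[label=\roman*)]
\item For every algebraic model $X(\R)\cong M$, we have $\Hh^*_\alg(X(\R))\subseteq\Hh^*_\cob(M)$.
\item There is an algebraic model $X(\R)\cong M$ with $\Hh^*_\alg(X(\R))=\Hh^*_\cob(M)$.
\end{enumerate}
In particular, a class is potentially algebraic if and only if it lies in $\Hh^*_\cob(M)$.
\end{theorem}

Part i) is a real version of Totaro's factorization of the cycle class map through complex cobordism \cite{totaro}. The main point is part ii), which says that there is no other obstruction.

\subsection{The classifying space of cycles and homotopy fixed points}

Our approach has a parallel in the work of Mantovani, Matszangosz and Wendt \cite{MMW} on classifying spaces of algebraic groups. They describe the real realization of ${\rm B}_{\text{\'et}}G$ both as the homotopy fixed points of complex conjugation and as a colimit of real loci of smooth varieties. The first description is computable, and the second gives access to the real cycle class map. We give two analogous descriptions for the motivic space
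\[
\cW_k=\Omega^\infty\Sigma^{2k,k}\MGL,
\]
which classifies algebraic cobordism cycles of codimension $k$. Here the two descriptions allow us to go backwards, from topological classes to algebraic cycles. The precise statement is the following, cf.~Theorem~\ref{thm:realization} and Proposition~\ref{prop:lift}.

\begin{theorem}\label{thm:main2}
Let $k\geq 1$.
\begin{enumerate}[label=\roman*)]
\item There are equivalences
\[
\ReR\cW_k\simeq\left(\Omega^\infty\Sigma^{2k,k}\MR\right)^{\Ct}\simeq\left(\Omega^\infty\Sigma^{2k,k}\MR\right)^{{\rm h}\Ct}.
\]
\item Every map $K\to\ReR\cW_k$ from a finite complex factors, up to homotopy, as a map $g\colon K\to Y(\R)$ followed by the realization of an algebraic cobordism class on a smooth projective variety $Y$. Moreover, one can arrange that $g_*\Hh_*(K)$ consists of algebraic classes.
\end{enumerate}
\end{theorem}

The last assertion is what the relative Nash--Tognoli theorem needs in order to replace $g$ by a regular map.

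Three ideas from elsewhere enter the proof. Part i) uses rigidity, in the manner of Suslin's computation of the K-theory of $\R$ \cite{suslin}. The smooth approximations are built from the geometric model for $\cW_k$ due to Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY}. The control on homology adapts Vishik's argument that unstable operations on algebraic cobordism are determined by their values on products of projective spaces \cite{vishik}. The spaces in part i) are the fixed points of the Real Wilson spaces of Hill and Hopkins \cite{HH}, and the $\cW_k$ are the subject of Hopkins' Wilson space hypothesis, cf.~\cite{BEH,ABH}. We use neither that hypothesis nor the results of \cite{HH}.

\subsection{Examples: torsion-free manifolds and the Benedetti--Ded\`o conjecture}

The criterion in Theorem~\ref{thm:main} belongs to stable homotopy theory. This has the following consequences, cf.~Section~\ref{sec:examples}.

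\begin{corollary}\label{cor:intro}
Let $M$ be a closed connected smooth manifold.
\begin{enumerate}[label=\roman*)]
\item The potentially algebraic classes form a subring of $\Hh^*(M)$. As a graded subgroup, it depends only on the stable homotopy type of $M$.
\item Every class in the image of $\MU^k(M)\to\Hh^k(M)$ is potentially algebraic, for $k$ even or odd.
\item If $\Hh_*(M,\Z)$ has no 2-torsion, then $M$ has an algebraic model all of whose mod 2 homology is algebraic.
\end{enumerate}
\end{corollary}

It also shows that the conjectured answer is too small.

\begin{theorem}\label{thm:counterexample}
There is a smooth affine real variety $X$ such that $X(\R)$ is a closed simply connected 12-manifold and $\Hh^3_\alg(X(\R))\not\subseteq A(X(\R))$.
\end{theorem}

\subsection*{Structure of the paper}

In Section~\ref{sec:prelims} we state the results we use from real algebraic geometry and cobordism. We compute the real realization of $\cW_k$ in Section~\ref{sec:realization} and construct the smooth approximations in Section~\ref{sec:approx}. In Section~\ref{sec:detection} we show that characteristic classes of cycles are detected on products of projective spaces. These results are combined in Section~\ref{sec:models} to construct algebraic models. Section~\ref{sec:examples} contains the applications.

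\section{Preliminaries on cycles, cobordism and realization}
\label{sec:prelims}

In this section, we fix notation and collect the known results on which the paper relies. Varieties are quasi-projective schemes over $\R$, and ${\bf Sm}$ is the category of smooth varieties. Singular (co)homology has coefficients in $\F_2$ unless stated otherwise. Limits and colimits of spaces, spectra and presheaves are homotopical. A spectrum is $n$-connective if its homotopy groups vanish in degrees $<n$.

\subsection{Algebraic classes}

For $X$ smooth, the Borel--Haefliger map ${\rm CH}^*(X)\to\Hh^*(X(\R))$ is a ring homomorphism with image $\Hh^*_\alg(X(\R))$. It commutes with pullbacks and proper pushforwards, and it sends Chern classes to Stiefel--Whitney classes, cf.~\cite{BH} and \cite[\S1.6]{BW}. For $X$ projective, we write $\Hh_*^\alg(X(\R))$ for the Poincar\'e dual homology classes. By resolution of singularities, they are spanned by the images of $[Z(\R)]$ under morphisms $Z\to X$ from smooth projective varieties. A class in $\MO_*(X(\R))$ is called \emph{algebraic} if it is represented by such a map $Z(\R)\to X(\R)$.

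\begin{theorem}[{\cite[Proposition~4.1]{BT}, \cite[Theorem~2.8.4]{AK}}]\label{thm:NT}
Let $Y$ be a smooth projective equidimensional variety, and let $g\colon M\to Y(\R)$ be a map from a closed manifold whose unoriented bordism class is algebraic. Then there are an algebraic model $X(\R)\cong M$ and a morphism $X\to Y$ which is homotopic to $g$ on real points.
\end{theorem}

\subsection{Algebraic cobordism}

For $X$ smooth, the group $\MGL^{2k,k}(X)=[X,\cW_k]$ is the Levine--Morel cobordism group $\Omega^k(X)$, by \cite{levine}. We use the following facts from \cite{LM}.
\begin{itemize}
\item $\Omega^*$ is an oriented cohomology theory. In particular, it satisfies the projective bundle formula and transversal base change, and $i_*1=c_1(\mathcal{O}(D))$ for a smooth divisor $i\colon D\to X$.
\item For $Z\subseteq X$ closed, the sequence $\Omega_*(Z)\to\Omega_*(X)\to\Omega_*(X\setminus Z)\to 0$ is exact. The group $\Omega_*(Z)$ is generated by projective morphisms from connected smooth varieties.
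\item $\Omega^*(\op{Spec}\R)$ is the Lazard ring $\mathbb{L}$. Every class on a connected smooth variety agrees with a class from $\mathbb{L}$ on a dense open subset.
\item The natural ring homomorphism $\Omega^*(X)\to{\rm CH}^*(X)$ is surjective.
\end{itemize}

We also need two theorems on the spectrum $\MGL$. We write $\MZ$ for the motivic cohomology spectrum.

\begin{theorem}[{Hopkins--Morel, Hoyois \cite[Theorem~7.12]{hoyois}}]\label{thm:HMH}
For polynomial generators $a_i\in\MGL_{2i,i}$, $i\geq 1$, of $\mathbb{L}$, there is an equivalence $\MGL/(a_1,a_2,\dots)\simeq\MZ$.
\end{theorem}

For an $\R$-algebra $A$, let $F_k(A)$ be the $\infty$-groupoid of derived $A$-algebras $D$ which are finite and quasi-smooth of virtual dimension $-k$. This means that $\pi_0D$ is a finite $A$-module, that $D$ is locally of finite presentation, and that the cotangent complex $L_{D/A}$ has Tor-amplitude $\leq 1$ and rank $-k$. We view $F_k$ as a presheaf on affine schemes.

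\begin{theorem}[{\cite[\S1.3]{EHKSY}}]\label{thm:EHKSY}
For $k\geq 1$, the motivic localization of the restriction of $F_k$ to smooth affine varieties is $\cW_k$.
\end{theorem}

\subsection{Realization functors}
\label{sec:functors}

The real realization $\ReR$ of presheaves of spaces on ${\bf Sm}$ is the colimit-preserving extension of $X\mapsto X(\R)$. It preserves finite products and inverts motivic equivalences. The equivariant realization $\ReC$ is a symmetric monoidal colimit-preserving functor from motivic spectra to genuine $\Ct$-spectra, extending $X\mapsto X(\C)$. See \cite[\S5]{MMW} and \cite[\S4.4]{HO} for both functors. From the Thom space construction we have $\ReC\MGL\simeq\MR$, and $\ReC\MZ$ is the Bredon cohomology spectrum $\Hh\underline{\Z}$ by \cite[\S4.6]{HO}.

For a motivic spectrum $E$, realization followed by restriction along $X(\R)\subseteq X(\C)$ sends $E$-cohomology classes of $X$ to maps $X(\R)\to\Omega^\infty(\ReC E)^{\Ct}$. By adjunction, this gives a comparison map
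\begin{equation}\label{eq:comparison}
\ReR(\Omega^\infty E)\to\Omega^\infty(\ReC E)^{\Ct}.
\end{equation}
For $E=\Sigma^{2k,k}\MGL$ we denote its target by $W_k$, so that $[K,W_k]=\MR^{2k,k}(K)$ for spaces $K$ with trivial action. The transformation \eqref{eq:thom} is given by a class $\iota_k\in\Hh^k(W_k)$. Pulling back $\iota_k$ defines a ring homomorphism
\[
\cl\colon\Omega^*(X)\to\MR^{2*,*}(X(\R))\to\Hh^*(X(\R)).
\]
By construction, $\cl$ is natural for all maps between smooth varieties in the motivic homotopy category.

The Schubert cells exhibit $\MR$ as a cell spectrum with finitely many cells $S^{2n,n}$ for each $n\geq 0$. Hence, for $k\geq 0$, the spectrum $(\Sigma^{2k,k}\MR)^{\Ct}$ is $k$-connective and has finitely generated homotopy groups.

\section{Real realization of the classifying space of cycles}
\label{sec:realization}

In this section, we show that \eqref{eq:comparison} is an equivalence for $E=\Sigma^{2k,k}\MGL$. We first turn both sides into exact functors of $E$, and then reduce to motivic cohomology.

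\subsection{Realization of presheaves of spectra}

Let $\lambda$ be the colimit-preserving functor from presheaves of spectra on ${\bf Sm}$ to spectra with $\lambda(\Sigma^\infty_+X)=\Sigma^\infty_+X(\R)$. It sends sectionwise $n$-connective presheaves to $n$-connective spectra, and it sends the constant presheaf with value $T$ to $T$.

Since $\ReR$ preserves colimits and finite products, it induces a colimit-preserving functor on grouplike $E_\infty$-monoids which is compatible with free objects. This functor is the restriction of $\lambda$ to sectionwise connective presheaves. For such a presheaf $G$ we therefore have
\begin{equation}\label{eq:loops}
\Omega^\infty\lambda(G)\simeq\ReR(\Omega^\infty G).
\end{equation}

By a \emph{real stalk} of a presheaf we mean its Nisnevich stalk at a point $x\in X(\R)$, for some $X\in{\bf Sm}$.

\begin{lemma}\label{lem:stalks}
If all real stalks of $G$ vanish, then $\lambda(G)=0$. Consequently, $\lambda$ inverts maps which are equivalences on real stalks.
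\end{lemma}

\begin{proof}
We have $G=\op{colim}_n\tau_{\geq -n}G$ for the sectionwise truncations, and $\lambda$ preserves connectivity. Using Postnikov towers, we may thus assume that $G$ is a presheaf of abelian groups.

For $s\in G(X)$, let $R_s\subseteq X$ be the sieve generated by the \'etale maps $U\to X$ on which $s$ vanishes, and put $G_s=\Z[X]/\Z[R_s]$. By assumption, the local homeomorphism $\bigsqcup U(\R)\to X(\R)$ is surjective. The space $\ReR(R_s)$ is the realization of its \v{C}ech nerve, and is therefore equivalent to $X(\R)$, cf.~\cite{DI}. Hence $\lambda(G_s)=0$. The real stalks of $G_s$ vanish as well, because a map to $X$ from a henselian local scheme with residue field $\R$ lifts to one of the $U$.

The natural map $\bigoplus_sG_s\to G$ is surjective. Its kernel $G'$ is again a presheaf of abelian groups with vanishing real stalks, and $\lambda(G)\simeq\Sigma\lambda(G')$. Iterating, we find that $\lambda(G)$ is $n$-connective for every $n$.
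\end{proof}

For a motivic spectrum $E$, let $\Gamma_E$ be the presheaf of mapping spectra $X\mapsto\op{map}(\Sigma^\infty_+X,E)$, and put $L(E)=\lambda(\Gamma_E)$. The construction of \eqref{eq:comparison} gives a natural map
\[
\alpha_E\colon L(E)\to(\ReC E)^{\Ct}.
\]
Both sides are exact functors of $E$ which preserve colimits. If the stalks of $\Gamma_E$ are $n$-connective, then $L(E)\simeq\lambda(\tau_{\geq n}\Gamma_E)$ by Lemma~\ref{lem:stalks}, so $L(E)$ is $n$-connective. If moreover $n\geq 0$, then \eqref{eq:loops} identifies $\Omega^\infty\alpha_E$ with \eqref{eq:comparison}.

\subsection{Motivic cohomology and cobordism}

\begin{proposition}\label{prop:EM}
The map $\alpha_E$ is an equivalence for $E=\Sigma^{2m,m}\MZ$ and $m\geq 0$.
\end{proposition}

\begin{proof}
It suffices to prove this modulo every prime $\ell$, and rationally.

By the Beilinson--Lichtenbaum theorem \cite{voevodsky}, the motivic complex $\Z/\ell(m)$ is the truncation in degrees $\leq m$ of the derived pushforward of $\mu_\ell^{\otimes m}$ from the \'etale site. A henselian local ring has the same \'etale cohomology as its residue field. So the map from the constant presheaf $\Gamma_{E/\ell}(\op{Spec}\R)$ to $\Gamma_{E/\ell}$ is an equivalence on real stalks. By Lemma~\ref{lem:stalks}, the map induced by $\alpha_{E/\ell}$ on homotopy groups is identified with the realization map
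\[
\Hh^{*,m}(\op{Spec}\R,\Z/\ell)\to\Hh^{*,m}_{\rm Bredon}({\rm pt},\underline{\Z/\ell}).
\]
This is an isomorphism for $m\geq 0$, cf.~\cite[\S4.6]{HO}. Indeed, for $\ell=2$ both sides are the weight $m$ part of $\F_2[\rho,\tau]$, and for $\ell$ odd both sides are the conjugation invariants of the corresponding groups over $\C$.

Rationally, the homotopy groups of the target of $\alpha_E$ are the conjugation invariants in those of $\Sigma^{2m}\Hh\Q$. So we get $\Q$ in degree $2m$ if $m$ is even, and zero otherwise. The map $\alpha_E$ is rationally surjective. For $m=0$ this is clear. For $m>0$ even, choose a map from $S^{2m}$ to a real Grassmannian which classifies a bundle $V$ with $p_{m/2}(V)\neq 0$. Together with the motivic Chern class $c_m$ of the tautological bundle, it defines an element of $\pi_{2m}L(E)$. The image of this element in $\Hh^{2m}(S^{2m},\Q)$ is $c_m(V\otimes\C)\neq 0$.

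For injectivity, we count dimensions. The presheaf $\Gamma_{\rm KGL}$ is sectionwise connective, and $\Omega^\infty{\rm KGL}\simeq\Z\times{\rm BGL}$ by \cite{MV}. Hence $\Omega^\infty L({\rm KGL})\simeq\Z\times{\rm BO}$. On the other hand, ${\rm KGL}_\Q\simeq\bigoplus_{m\in\Z}\Sigma^{2m,m}\MZ_\Q$, cf.~\cite{riou}. It follows that
\[
\bigoplus_{m\in\Z}\pi_jL(\Sigma^{2m,m}\MZ)\otimes\Q
\]
is one-dimensional for $j=0,4,8,\dots$ and zero otherwise. The classes constructed above account for all of this.
\end{proof}

\begin{theorem}\label{thm:realization}
For $k\geq 0$, the comparison map $\ReR\cW_k\to W_k$ is an equivalence.
\end{theorem}

\begin{proof}
Let $C(E)$ be the cofiber of $\alpha_E$, and put $C_m=C(\Sigma^{2m,m}\MGL)$ for $m\geq 0$. The stalks of $\Gamma_{\Sigma^{2m,m}\MGL}$ are $m$-connective, by Morel's connectivity theorem, cf.~\cite[\S\S2--3]{hoyois}. Together with Section~\ref{sec:functors}, this shows that $C_m$ is $m$-connective.

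Let $Q$ be the cofiber of $\MGL\to\MZ$. By Proposition~\ref{prop:EM}, we have $\Sigma C_m\simeq C(\Sigma^{2m,m}Q)$. By Theorem~\ref{thm:HMH}, the spectrum $Q$ has an exhaustive increasing filtration with quotients $\Sigma^s\Sigma^{2n,n}\MGL$, where $s,n\geq 1$. Thus $\Sigma C_m$ has such a filtration with quotients $\Sigma^sC_{m+n}$. If every $C_m$ is $(m+t)$-connective, it follows that every $C_m$ is $(m+t+1)$-connective. By induction, $C_m=0$ for all $m\geq 0$.
\end{proof}

\begin{remark}
Hu and Kriz \cite[Theorem~4.1]{HK} proved that $\MR$ is cofree, so $W_k$ is also the homotopy fixed point space of $\Omega^\infty\Sigma^{2k,k}\MR$. This completes the proof of Theorem~\ref{thm:main2} i). We will only use the description by genuine fixed points.
\end{remark}

\section{Approximation by smooth varieties}
\label{sec:approx}

In this section, we construct smooth approximations of $\cW_k$. They take the place of the admissible gadgets used for ${\rm B}_{\text{\'et}}G$ in \cite{MMW}. Fix $k\geq 1$ and write $F=F_k$. We show that points of $F$ can be glued along closed subschemes and extended to smooth varieties. Conditions of this kind appear in Mathew's criterion for left Kan extension from smooth algebras, cf.~\cite[Appendix~A]{EHKSY}.

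\subsection{Gluing and extending cycles}

\begin{lemma}\label{lem:gluing}
Let $A\to C\leftarrow B$ be surjections of finitely generated $\R$-algebras, and let $P=A\times_CB$. Then $F(P)\simeq F(A)\times_{F(C)}F(B)$.
\end{lemma}

\begin{proof}
We use derived Milnor patching, cf.~\cite[Theorem~16.2.0.2 and \S16.2.3]{SAG}. For a pullback of connective rings along $\pi_0$-surjections, base change identifies connective modules with compatible pairs of connective modules. Moreover, perfectness and bounds on the Tor-amplitude can be checked on the two pieces.

The equivalence is symmetric monoidal. Since we are in characteristic zero, it identifies derived $P$-algebras $D$ with compatible pairs $(D_A,D_B)$. It remains to show that $D\in F(P)$ if $D_A\in F(A)$ and $D_B\in F(B)$. Finite quasi-smooth algebras are perfect as modules. So $D$ is a perfect $P$-module, and $\pi_0D$ is finite and finitely presented over $P$. Applying patching to $D\simeq D_A\times_{D_C}D_B$, we see that $L_{D/P}$ is perfect of Tor-amplitude $\leq 1$ and rank $-k$. Finally, $D$ is locally of finite presentation by \cite[Theorem~7.4.3.18]{HA}.
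\end{proof}

\begin{lemma}\label{lem:extension}
Let $B$ be a finitely generated $\R$-algebra. Every $D\in F(B)$ is obtained by base change from an element of $F(A')$, for some map $A'\to B$ from a smooth $\R$-algebra.
\end{lemma}

\begin{proof}
We first write $D$ as a derived zero locus. Choose a map $B[x]=B[x_1,\dots,x_n]\to D$ which is surjective on $\pi_0$, with kernel $J\subseteq B[x]$. Then $L_{D/B[x]}\simeq N[1]$ for a projective $D$-module $N$ of rank $n+k$. By \cite[Tag~07M5]{stacks}, there is an \'etale $B[x]$-algebra $U$ with $U/JU=\pi_0D$ over which $\pi_0N$ lifts to a projective module $\tilde N$ of rank $n+k$.

The map $U\to\pi_0D$ lifts to a map $U\to D$ of $B[x]$-algebras, whose fiber we denote by $\mathfrak{J}$. The module $\pi_0\mathfrak{J}$ surjects onto $JU$, and $\pi_0\mathfrak{J}/J\pi_0\mathfrak{J}\cong\pi_0N$, cf.~\cite[\S7.4.3]{HA}. Lift $\tilde N\to\pi_0N$ to a map $\tilde N\to\mathfrak{J}$. This gives a cosection $s\colon\tilde N\to U$ and a map $\op{Kos}(s)\to D$ from its Koszul algebra. We have $s(\tilde N)+J^2U=JU$. By Nakayama's lemma, we may assume $s(\tilde N)=JU$ after inverting an element of $1+JU$. Now $\op{Kos}(s)\to D$ is an isomorphism on $\pi_0$ and on cotangent complexes, and hence is an equivalence.

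Next, write $B=A/I$ with $A$ a polynomial ring. By \cite[Tags~04D1, 07M5]{stacks}, the pair $(U,\tilde N)$ lifts to an \'etale $A[x]$-algebra with a projective module of rank $n+k$. Then $s$ lifts to a cosection $s'$. The $A$-algebra $D'=\op{Kos}(s')$ is quasi-smooth of virtual dimension $-k$, and its base change to $B$ is $D$.

It remains to achieve finiteness. Let $A^h$ be the henselization of $A$ along $I$. The algebra $\pi_0(D'\otimes_AA^h)$ is of finite type over $A^h$, and it is finite modulo $I$. By Zariski's main theorem \cite[Tag~09XH]{stacks} and the lifting of idempotents, it is the product of a finite $A^h$-algebra and an algebra which vanishes modulo $I$. The decomposition and the finiteness of the first factor already hold over some \'etale $A$-algebra $A'$ with $A'/IA'=B$. The corresponding factor of $D'\otimes_AA'$ is the required element of $F(A')$.
\end{proof}

\subsection{The approximation theorem}

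\begin{proposition}\label{prop:approx}
For $k\geq 1$, the motivic space $\cW_k$ is a filtered colimit of motivic spaces $T_a$, such that each map $T_a\to\cW_k$ factors through a smooth projective equidimensional variety in the motivic homotopy category.
\end{proposition}

\begin{proof}
As a presheaf on smooth affine varieties, $F$ is the colimit of the smooth affine varieties over it. The indexing simplicial set is the filtered union of its finite subsets, and each of these receives a cofinal map from a finite poset, cf.~\cite[\S4.2.3]{HTT}. By Theorem~\ref{thm:EHKSY}, it is therefore enough to factor a map
\[
T=\op{colim}_{i\in I}Y_i\to F,
\]
where $(Y_i)$ is a diagram of smooth affine varieties indexed by a finite poset $I$, and the colimit is taken in presheaves.

We replace $(Y_i)$ by a diagram $Y_i'=Y_i\times\A^{n_i}$ which can be glued along closed immersions. For a downward closed subset $J\subseteq I$ on which this diagram has been defined, let $S_J$ be the colimit of $(Y_j')_{j\in J}$ in affine schemes. Suppose that the diagram has been defined on $\{j<i\}$, and that $S_{<i}$ is of finite type. Choose a closed immersion $S_{<i}\to\A^{n_i}$. Together with the natural map $S_{<i}\to Y_i$, it gives a closed immersion $S_{<i}\to Y_i'$. This extends the diagram, and its projection to $(Y_j)$, to the index $i$.

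If $i$ is maximal in $J$, then
\[
S_J=S_{J\setminus\{i\}}\sqcup_{S_{<i}}Y_i'.
\]
Pushouts of affine schemes of finite type along two closed immersions are of finite type, and contain both pieces as closed subschemes. By induction on the size of $J$, we conclude that $S_J$ is of finite type, so that the construction can continue, and that $S_{J'}\to S_J$ is a closed immersion for all downward closed $J'\subseteq J$. The same induction, using Lemma~\ref{lem:gluing}, gives
\[
F(S_I)\simeq\lim_{i\in I}F(Y_i').
\]

Put $T'=\op{colim}_iY_i'$, taken in presheaves. We have shown that the composite $T'\to T\to F$ factors through $S_I$. By Lemma~\ref{lem:extension}, it factors through a smooth affine variety $Y^\circ$. Since $T'\to T$ is a motivic equivalence, we obtain a factorization $T\to Y^\circ\to\cW_k$.

Multiplying the components of $Y^\circ$ by affine spaces, we may assume that $Y^\circ$ is equidimensional. Let $Y$ be a smooth projective compactification. As $\Omega^k(Y)\to\Omega^k(Y^\circ)$ is surjective, the map $Y^\circ\to\cW_k$ extends to $Y$ up to homotopy.
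\end{proof}

\section{Characteristic classes of cycles and the real cycle class map}
\label{sec:detection}

In this section, we study natural ways of assigning cohomology classes on the real locus to cobordism cycles. Throughout, $P$ denotes a finite product of projective spaces, possibly a point. The following is a variant of the uniqueness part of Vishik's theorem \cite{vishik}. His result does not apply directly, because cohomology of the real locus lacks the required localization property, so we give a proof along the same lines.

\begin{proposition}\label{prop:detection}
Let $\theta\colon\Omega^k(X)\to\Hh^n(X(\R))$ be a natural transformation of presheaves of sets on ${\bf Sm}$. If $\theta$ vanishes on all products of projective spaces, then $\theta=0$.
\end{proposition}

\begin{proof}
We show by induction on $e=\dim X$ that $\theta$ vanishes on $X\times P$ for all $P$. The case $e=0$ is the hypothesis. To lighten the notation, we write $i$ also for $i\times{\rm id}_P$, and similarly for other maps.

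\emph{Step 1.} Let $\dim X=e>0$, and let $i\colon D\to X$ be a smooth divisor. We claim that
\begin{equation}\label{eq:divisor}
\theta(\xi+i_*\gamma)=\theta(\xi)\qquad\text{for all }\xi\in\Omega^k(X\times P),\ \gamma\in\Omega^{k-1}(D\times P).
\end{equation}
Let $\mathcal{X}$ be the blow-up of $X\times\A^1$ along $D\times 0$. Its exceptional divisor is a $\PP^1$-bundle $\pi\colon E\to D$. For $t=0,1$, let $X_t\cong X$ be the strict transform of $X\times t$. Let $j\colon D\times\A^1\to\mathcal{X}$ be the strict transform of $D\times\A^1$. It is disjoint from $X_0$, meets $X_1$ transversally in $D$, and meets $E$ transversally in a section $D'$ of $\pi$. With $\tilde\xi$ and $\tilde\gamma$ the pullbacks of $\xi$ and $\gamma$, consider
\[
u=\theta(\tilde\xi+j_*\tilde\gamma)-\theta(\tilde\xi)\in\Hh^n((\mathcal{X}\times P)(\R)).
\]
The class $u$ vanishes on $X_0\times P$, and it restricts to $\theta(\xi+i_*\gamma)-\theta(\xi)$ on $X_1\times P$.

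On $E\times P$, the two arguments of $\theta$ restrict to
\[
\pi^*i^*\xi+c_1(\mathcal{O}(D'))\,\pi^*\gamma\qquad\text{and}\qquad\pi^*i^*\xi.
\]
Write $\mathcal{O}(D')$ as a quotient of two globally generated line bundles on $E$. Then both classes are pulled back along a morphism $E\times P\to D\times\PP^a\times\PP^b\times P$. By the inductive hypothesis for $D$, the class $u$ vanishes on $E\times P$.

Now let $c\in\Hh_n((X\times P)(\R))$, and let $c_0,c_1\in\Hh_n((\mathcal{X}\times P)(\R))$ be its images under the inclusions of $X_0\times P$ and $X_1\times P$. The difference $c_1-c_0$ maps to zero under the blow-down. By excision, the blow-down induces an isomorphism
\[
\Hh_n\big((\mathcal{X}\times P)(\R),(E\times P)(\R)\big)\cong\Hh_n\big((X\times\A^1\times P)(\R),(D\times 0\times P)(\R)\big).
\]
So $c_1-c_0$ comes from $(E\times P)(\R)$. Therefore $\langle u,c_1\rangle=\langle u,c_0\rangle=0$, which proves \eqref{eq:divisor}.

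\emph{Step 2.} We may assume that $X$ is connected. Let $\xi\in\Omega^k(X\times P)$. By the projective bundle formula, $\xi$ is a polynomial in the hyperplane classes of $P$ with coefficients in $\Omega^*(X)$. Hence there is a dense open $U\subseteq X$ such that $\xi$ agrees on $U\times P$ with a class $\xi_0$ pulled back from $P$.

Choose a projective birational morphism $p\colon X'\to X$, with $X'$ smooth, such that the complement of $p^{-1}(U)$ is a union of smooth divisors $i_r\colon D_r\to X'$. By the localization sequence,
\[
p^*\xi=\xi_0+\sum_r(i_r)_*\gamma_r
\]
for some $\gamma_r\in\Omega^{k-1}(D_r\times P)$. Repeated use of \eqref{eq:divisor} gives $p^*\theta(\xi)=\theta(\xi_0)=0$. On real points, $p$ is a proper map of mod 2 degree one, so $p^*$ is injective. Hence $\theta(\xi)=0$.
\end{proof}

As a first consequence, we obtain Theorem~\ref{thm:main} i).

\begin{corollary}\label{cor:necessary}
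For $X$ smooth, $\cl$ is the composite of $\Omega^*(X)\to{\rm CH}^*(X)$ with the Borel--Haefliger map. In particular,
\[
\Hh^*_\alg(X(\R))=\cl(\Omega^*(X))\subseteq\Hh^*_\cob(X(\R)).
\]
\end{corollary}

\begin{proof}
Both maps are natural graded ring homomorphisms. Both send the hyperplane class of $\PP^n$ to the generator of $\Hh^1(\R\PP^n)$, and both kill the elements of $\mathbb{L}$ of negative degree. So they agree on products of projective spaces, and Proposition~\ref{prop:detection} applies to their difference.
\end{proof}

The second consequence is the homology statement we need. In view of Theorem~\ref{thm:realization}, it should be compared with the computations in \cite{HH}.

\begin{corollary}\label{cor:span}
For $k\geq 1$, the homology of $\ReR\cW_k$ is spanned by the classes $\ReR(\xi)_*[P(\R)]$, where $P$ is a product of projective spaces and $\xi\in\Omega^k(P)$.
\end{corollary}

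\begin{proof}
Let $u\in\Hh^n(\ReR\cW_k)$ annihilate all these classes, and put $\theta(\xi)=\ReR(\xi)^*u$. The homology of $P(\R)$ is spanned by products of linear subspaces, so $\theta$ vanishes on every $P$. By Proposition~\ref{prop:detection}, $\theta=0$. On the other hand, Proposition~\ref{prop:approx} shows that every homology class of $\ReR\cW_k$ comes from the real locus of a smooth variety. Hence $u=0$.
\end{proof}

\section{Construction of algebraic models}
\label{sec:models}

In this section, we prove Theorem~\ref{thm:main2} ii) and Theorem~\ref{thm:main} ii). The maps produced by Proposition~\ref{prop:approx} need not be morphisms of varieties, so we first check that they preserve algebraic classes.

\subsection{Lifting Real cobordism classes}

\begin{lemma}\label{lem:graph}
Let $Z$ and $Y$ be smooth projective equidimensional varieties, and let $\varphi\colon Z\to Y$ be a map in the motivic homotopy category. Then $\ReR(\varphi)_*[Z(\R)]\in\Hh_*^\alg(Y(\R))$.
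\end{lemma}

\begin{proof}
Let $\delta\in\Omega^{\dim Y}(Y\times Y)$ be the class of the diagonal. By Corollary~\ref{cor:necessary}, the class
\[
\cl((\varphi\times{\rm id})^*\delta)=(\ReR(\varphi)\times{\rm id})^*\cl(\delta)
\]
is algebraic, and it is Poincar\'e dual to the graph of $\ReR(\varphi)$ in $Z(\R)\times Y(\R)$. The claim follows by pushing forward to $Y(\R)$.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $K$ be a finite complex, let $k\geq 1$, and let $\eta\in\MR^{2k,k}(K)$. There are a smooth projective equidimensional variety $Y$, a class $\xi\in\Omega^k(Y)$ and a map $g\colon K\to Y(\R)$ such that
\begin{enumerate}[label=\roman*)]
\item the realization of $\xi$ in $\MR^{2k,k}(Y(\R))$ pulls back to $\eta$, and
\item $g_*\Hh_*(K)\subseteq\Hh_*^\alg(Y(\R))$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:realization}, $\eta$ is given by a map $f\colon K\to\ReR\cW_k$. Choose a basis $(c_r)$ of $\Hh_*(K)$. By Corollary~\ref{cor:span}, there are finitely many maps $\xi_{rs}\colon P_{rs}\to\cW_k$ from products of projective spaces with
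\begin{equation}\label{eq:relations}
f_*c_r=\sum_s\ReR(\xi_{rs})_*[P_{rs}(\R)].
\end{equation}
Write $\cW_k=\op{colim}T_a$ as in Proposition~\ref{prop:approx}. Finite complexes are compact spaces, smooth varieties are compact motivic spaces, and both $\ReR$ and homology commute with filtered colimits. So for large $a$, the map $f$ lifts to $\ReR T_a$, the $\xi_{rs}$ lift to $T_a$, and the relations \eqref{eq:relations} hold for these lifts in $\Hh_*(\ReR T_a)$.

Factor $T_a\to\cW_k$ as $T_a\to Y\xrightarrow{\xi}\cW_k$, and let $g$ be the composite $K\to\ReR T_a\to Y(\R)$. Then i) holds by construction, and ii) follows from \eqref{eq:relations} and Lemma~\ref{lem:graph}.
\end{proof}

\subsection{From homology to bordism}

The next lemma is known, cf.~\cite{IS}. We include the short proof.

\begin{lemma}\label{lem:bordism}
Let $Y$ be a smooth projective variety, and let $g\colon M\to Y(\R)$ be a map from a closed manifold with $g_*\Hh_*(M)\subseteq\Hh_*^\alg(Y(\R))$. Then the unoriented bordism class of $g$ is algebraic.
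\end{lemma}

\begin{proof}
For a map $f\colon N\to Y(\R)$ from a closed manifold and a monomial $w$ in the Stiefel--Whitney classes, put $w(f)=f_*(w(TN)\cap[N])$. This is an additive bordism invariant. It is an algebraic homology class if the bordism class of $f$ is algebraic. By assumption, it is also algebraic for $f=g$.

The $\MO_*$-module $\MO_*(Y(\R))$ is free on any family of maps from closed manifolds which represents a basis of homology \cite[\S17]{CF}. Moreover, $\MO_*$ consists of classes of real loci of smooth projective varieties \cite{milnor}. Choose a basis of $\Hh_*^\alg(Y(\R))$ represented by morphisms, and complete it by maps $f_j\colon N_j\to Y(\R)$. Then
\[
[g]=\beta+\sum_j\nu_j[f_j],
\]
with $\beta$ algebraic and $\nu_j\in\MO_*$. Suppose that some $\nu_j$ is nonzero, and let $e$ be the largest value of $\dim N_j$ for such $j$. For every $w$ of degree $\dim M-e$, we get
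\[
w(g)-w(\beta)=\sum_{\dim N_j=e}w[\nu_j]\cdot(f_j)_*[N_j].
\]
The left-hand side is algebraic, and the classes $(f_j)_*[N_j]$ are linearly independent modulo algebraic classes. So all Stiefel--Whitney numbers of these $\nu_j$ vanish, which is a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

We prove a slightly stronger form of Theorem~\ref{thm:main} ii).

\begin{theorem}\label{thm:model}
Every closed connected smooth manifold $M$ has an algebraic model $X(\R)\cong M$ such that $\Omega^k(X)\to\MR^{2k,k}(M)$ is surjective for all $k\geq 1$. For this model, $\Hh^*_\alg(X(\R))=\Hh^*_\cob(M)$.
\end{theorem}

\begin{proof}
By Section~\ref{sec:functors}, the groups $\MR^{2k,k}(M)$ are finitely generated, and they vanish for $k>\dim M$. Choose homogeneous generators $\eta_1,\dots,\eta_r$ of their direct sum over $k\geq 1$. Let $(Y_i,\xi_i,g_i)$ be the data provided by Proposition~\ref{prop:lift} for $\eta_i$. Put $Y=\prod_iY_i$ and $g=(g_i)\colon M\to Y(\R)$.

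The map $g$ factors through the diagonal $M\to M^r$. By the K\"unneth formula, $g_*\Hh_*(M)$ is therefore contained in $\bigotimes_i(g_i)_*\Hh_*(M)$, which consists of algebraic classes. By Lemma~\ref{lem:bordism} and Theorem~\ref{thm:NT}, there are an algebraic model $X(\R)\cong M$ and a morphism $X\to Y$ which is homotopic to $g$ on real points. The pullback of $\xi_i$ to $X$ realizes to $\eta_i$, which proves surjectivity.

The last assertion follows from Corollary~\ref{cor:necessary} in positive degrees, and from the connectedness of $M$ in degree zero.
\end{proof}

\section{Examples}
\label{sec:examples}

In this section, we deduce Corollary~\ref{cor:intro} and Theorem~\ref{thm:counterexample}.

\subsection{Classes from complex cobordism}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
By Theorem~\ref{thm:main}, the potentially algebraic classes are those in $\Hh^*_\cob(M)$, and they form the ring of algebraic classes of one model. The map \eqref{eq:thom} is induced by a map of spectra $(\Sigma^{2k,k}\MR)^{\Ct}\to\Sigma^k\Hh\F_2$, so its image is a stable homotopy invariant. This proves i).

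For ii), we use the norm construction. Represent a class in $\MU^k(M)$ by a map $f\colon M_+\wedge S^m\to\MU(n)$, with $2n-m=k$. Smashing $f$ with itself and restricting to the diagonal of $M$ gives a map
\[
M_+\wedge S^m\wedge S^m\to\MU(n)\wedge\MU(n),
\]
which is equivariant for the exchange of factors. With this action, $S^m\wedge S^m\cong S^{\C^m}$. The target is the Thom space of $\gamma_n\times\overline{\gamma}_n$, where $\gamma_n$ is the tautological bundle, and the exchange of factors is conjugate linear on this bundle. So it is a Real bundle of rank $2n$, and its classifying map gives an equivariant map $M_+\wedge S^{\C^m}\to\MU(2n)$. On fixed points, this is $f$ followed by the forgetful map $\MU(n)\to\MO(2n)$, which preserves Thom classes. Hence the image of $f$ in $\Hh^k(M)$ lies in $\Hh^k_\cob(M)$.

For iii), the assumption implies that every mod 2 class has an integral lift. The differentials in the Atiyah--Hirzebruch spectral sequence for $\MU^*(M)$ are torsion, so they vanish after localizing at 2. Thus $\MU^k(M)\to\Hh^k(M)$ is surjective for every $k$. By ii), $\Hh^*_\cob(M)=\Hh^*(M)$, and Theorem~\ref{thm:main} ii) applies.
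\end{proof}

\subsection{A counterexample to the Benedetti--Ded\`o conjecture}

We distinguish algebraic classes from classes of submanifolds by a relation of the type used by Thom \cite{thom}. For a cohomology class $y$, put
\[
\Theta(y)=y^2\cdot\Sq^2\Sq^1y+y\cdot\Sq^1y\cdot\Sq^2y+(\Sq^1y)^3.
\]
The Thom class $U$ of a real vector bundle satisfies
\[
\Sq^1U=w_1U,\qquad\Sq^2U=w_2U,\qquad\Sq^2\Sq^1U=(w_1w_2+w_1^3)U.
\]
Hence $\Theta(U)=0$, and so $\Theta(y)=0$ whenever $y$ is the class of a smooth submanifold.

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
Let $N=S^3\times\R\PP^9$, and let $b\in\Hh^3(S^3)$ and $t\in\Hh^1(\R\PP^9)$ be the generators. The class $x_N=b+t^3$ is algebraic on the standard model. By Corollary~\ref{cor:necessary}, it is the pullback of $\iota_3$ along a map $N\to W_3$. We have $x_N^2=t^6$, $\Sq^1x_N=t^4$, $\Sq^2x_N=t^5$ and $\Sq^2\Sq^1x_N=0$. Therefore
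\[
\Theta(x_N)=b\,t^9\neq 0.
\]
The stable normal bundle of $N$ has total Stiefel--Whitney class $(1+t^2)^{-5}$. In particular, it is orientable and has $w_3=0$.

In the cofiber sequence
\[
(\Sigma^{6,3}\MR)_{{\rm h}\Ct}\to(\Sigma^{6,3}\MR)^{\Ct}\to\Sigma^3\MO,
\]
the first term is 6-connective. So $W_3$ is 2-connected, and $\Hh^3(W_3)$ is generated by $\iota_3$. The space ${\rm BSO}\times W_3$ is simply connected and has finitely generated homotopy groups. Consider the map $N\to{\rm BSO}\times W_3$ whose first component classifies the stable normal bundle. By surgery below the middle dimension \cite{kreck}, it is bordant to a 6-connected map $M\to{\rm BSO}\times W_3$ from a closed 12-manifold. Then $M$ is simply connected. Writing $w_2$, $w_3$ and $x$ for the pullbacks of the universal classes and of $\iota_3$, we have
\[
\Hh^1(M)=0,\qquad\Hh^2(M)=\F_2w_2,\qquad\Hh^3(M)=\F_2w_3\oplus\F_2x.
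\]
By construction, $x\in\Hh^3_\cob(M)$. By Theorem~\ref{thm:main}, it is algebraic on some model $X(\R)\cong M$.

It remains to show that $x\notin A(M)$. Since $\Hh^1(M)=0$, the degree 3 part of $A(M)$ is spanned by the classes $w_3(V)$ of vector bundles and the classes of submanifolds of codimension 3. By the Wu formula, $w_3(V)=\Sq^1w_2(V)\in\F_2w_3$. By bordism invariance,
\[
\langle\Theta(x),[M]\rangle=\langle\Theta(x+w_3),[M]\rangle=\langle\Theta(x_N),[N]\rangle=1.
\]
So neither $x$ nor $x+w_3$ is the class of a submanifold. The degree 3 part of $A(M)$ is thus contained in $\F_2w_3$, which does not contain $x$.
\end{proof}

\begin{thebibliography}{BEH+21}

\bibitem[AK92]{AK} S.~Akbulut and H.~King, \emph{Topology of real algebraic sets}, MSRI Publ. 25, Springer, 1992.

\bibitem[AK93]{AK93} S.~Akbulut and H.~King, \emph{Transcendental submanifolds of $\R^n$}, Comment. Math. Helv. 68 (1993).

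\bibitem[ABH26]{ABH} A.~Asok, T.~Bachmann and M.~J.~Hopkins, \emph{Algebraic vs. analytic: a survey}, arXiv:2607.26190.

\bibitem[BEH+21]{BEH} T.~Bachmann, E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo and M.~Yakerson, \emph{On the infinite loop spaces of algebraic cobordism and the motivic sphere}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).

\bibitem[BD84]{BD} R.~Benedetti and M.~Ded\`o, \emph{Counterexamples to representing homology classes by real algebraic subvarieties up to homeomorphism}, Compositio Math. 53 (1984), 143--151.

\bibitem[BT80]{BT} R.~Benedetti and A.~Tognoli, \emph{On real algebraic vector bundles}, Bull. Sci. Math. 104 (1980).

\bibitem[BW20]{BW} O.~Benoist and O.~Wittenberg, \emph{On the integral Hodge conjecture for real varieties, I}, Invent. Math. 222 (2020).

\bibitem[BK93]{BK} J.~Bochnak and W.~Kucharz, \emph{Algebraic cycles and approximation theorems in real algebraic geometry}, Trans. Amer. Math. Soc. 337 (1993), 463--472.

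\bibitem[BH61]{BH} A.~Borel and A.~Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).

\bibitem[CF64]{CF} P.~E.~Conner and E.~E.~Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem[DI04]{DI} D.~Dugger and D.~C.~Isaksen, \emph{Topological hypercovers and $\A^1$-realizations}, Math. Z. 246 (2004).

\bibitem[EHK+20]{EHKSY} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo and M.~Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020), arXiv:1908.02162.

\bibitem[HO16]{HO} J.~Heller and K.~Ormsby, \emph{Galois equivariance and stable motivic homotopy theory}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[HH18]{HH} M.~A.~Hill and M.~J.~Hopkins, \emph{Real Wilson spaces I}, arXiv:1806.11033.

\bibitem[Hoy15]{hoyois} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015).

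\bibitem[HK01]{HK} P.~Hu and I.~Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology 40 (2001).

\bibitem[IS88]{IS} F.~Ischebeck and H.-W.~Sch\"ulting, \emph{Rational and homological equivalence for real cycles}, Invent. Math. 94 (1988).

\bibitem[Kre99]{kreck} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).

\bibitem[Kuc08]{kucharz08} W.~Kucharz, \emph{Homology classes of real algebraic sets}, Ann. Inst. Fourier 58 (2008), 989--1022.

\bibitem[Kuc09]{kucharz09} W.~Kucharz, \emph{Cycles on algebraic models of smooth manifolds}, J. Eur. Math. Soc. 11 (2009), 393--405.

\bibitem[Lev09]{levine} M.~Levine, \emph{Comparison of cobordism theories}, J. Algebra 322 (2009).

\bibitem[LM07]{LM} M.~Levine and F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, Princeton Univ. Press, 2009.

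\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lur18]{SAG} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[MMW26]{MMW} L.~Mantovani, \'A.~K.~Matszangosz and M.~Wendt, \emph{Equivariant real cycle class map and Witt-sheaf cohomology of classifying spaces}, arXiv preprint, February 2026.

\bibitem[Mil65]{milnor} J.~Milnor, \emph{On the Stiefel--Whitney numbers of complex manifolds and of spin manifolds}, Topology 3 (1965).

\bibitem[MV99]{MV} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem[Rio10]{riou} J.~Riou, \emph{Algebraic K-theory, $\A^1$-homotopy and Riemann--Roch theorems}, J. Topol. 3 (2010).

\bibitem[Sta]{stacks} The Stacks project authors, \emph{The Stacks project}.

\bibitem[Sus84]{suslin} A.~A.~Suslin, \emph{On the K-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem[Tei95]{teichner} P.~Teichner, \emph{6-dimensional manifolds without totally algebraic homology}, Proc. Amer. Math. Soc. 123 (1995).

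\bibitem[Tho54]{thom} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).

\bibitem[Tot97]{totaro} B.~Totaro, \emph{Torsion algebraic cycles and complex cobordism}, J. Amer. Math. Soc. 10 (1997).

\bibitem[Vis20]{vishik} A.~Vishik, \emph{Operations and poly-operations in algebraic cobordism}, Adv. Math. 366 (2020).

\bibitem[Voe11]{voevodsky} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\end{thebibliography}

\end{document}
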